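\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,slashed}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\sph}{\mathbb S}
\newcommand{\mc}{\mathcal}
\newcommand{\pa}{\partial}
\newcommand{\ul}{\underline}
\newcommand{\ol}{\overline}
\newcommand{\de}{\mathrm d}
\newcommand{\sn}{\slashed\nabla}
\newcommand{\rn}{\mathring\nabla}
\newcommand{\pp}{\mathfrak p}
\newcommand{\ww}{\mathsf w}
\newcommand{\eps}{\epsilon}
\newcommand{\les}{\lesssim}
\newcommand{\Err}{\mathrm{Err}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}

\title{The Einstein vacuum equations on the expanding region of Kerr-de Sitter spacetimes: scattering from infinity and singular cosmological horizons}
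\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the Einstein vacuum equations with positive cosmological constant backwards from data at the future boundary which approach subextremal Kerr-de Sitter data at an integrable rate. No symmetry is assumed. The solution exists up to the cosmological horizons, and the metric extends continuously to them. Its Christoffel symbols are square integrable if the data decay like $e^{-\beta t}$ with $\beta>\kappa/2$, where $\kappa$ is the surface gravity, and this threshold is sharp. For every rate $t^{-p}$ with $p>1$, and every rate $e^{-\beta t}$ with $0<\beta<\kappa$, an open and dense set of data produces a horizon across which there is no Lipschitz extension. This establishes for the cosmological horizon the picture that Dafermos, Holzegel and Rodnianski conjectured for the event horizon. Superexponentially decaying data yield smooth black hole spacetimes instead.
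\end{abstract}

\section{Introduction}

This paper concerns the scattering problem for the Einstein vacuum equations
\begin{equation}\label{EVE}
\Ric(g)=\Lambda g,\qquad \Lambda>0,
\end{equation}
in $3+1$ dimensions, near the \emph{expanding region} $\mc R^+$ of a subextremal Kerr-de Sitter spacetime. This region has a spacelike conformal boundary $\Sigma^+\simeq\RR\times\sph^2$ in the future. Its past boundary consists of two cosmological horizons $\mc C^+$ and $\ol{\mc C}^+$, which meet in a sphere and terminate at the two ends $\iota^+$ and $\ol\iota^+$ of $\Sigma^+$. We prescribe data on $\Sigma^+$, and ask whether the solution reaches the horizons and how regular it is there. The obstacle is the \emph{blueshift}, which amplifies transversal derivatives of backward solutions exponentially.

\emph{Scattering data} on a $3$-manifold $\Sigma^+$ are a pair $d=(h,D)$, where $h$ is a smooth Riemannian metric and $D$ is a smooth symmetric $2$-tensor which is transverse traceless (TT): $\tr_hD=0$ and $\dv_hD=0$. By a theorem of Friedrich \cite{Fr86}, they determine a unique solution of \eqref{EVE} near $\Sigma^+$ for which $h$ is the conformal boundary metric and $D$ is the electric part of the rescaled Weyl tensor. We call its maximal globally hyperbolic extension the \emph{development} of $d$.

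The Kerr-de Sitter metric with parameters $\pp$ has data $d_\pp$ on $\RR_x\times\sph^2$ which do not depend on $x$. Here $x=\kappa t$, where $\kappa$ is the surface gravity of the cosmological horizons, and $\iota^+$ lies at $x=+\infty$. We write $\pa$ for the covariant derivative of the standard cylinder.

Fix $\nu\in[\frac34,1)$ and put $\mu=1-\nu$. A \emph{weight} is a function $w:\RR\to(0,\infty)$ with
\begin{equation}\label{weight}
\int_\RR w\,\de x\le1,\qquad w(x')\le e^{\nu|x-x'|}w(x)\quad\text{for all }x,x'.
\end{equation}
These conditions imply $w\le1$ and $w(x)\to0$ as $|x|\to\infty$. Examples are multiples of $(2p+|x|)^{-p}$ with $p>1$, and of $e^{-\nu'|x|}$ with $0<\nu'\le\nu$.

Our first theorem says that integrable decay suffices to reach the horizons.

\begin{theorem}[Scattering up to the cosmological horizons]\label{thm:exist}
Fix subextremal parameters $\pp_0$. There are $N_0=N_0(\nu)$ and $\eps_0>0$ such that the following holds for every weight $w$.
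\begin{enumerate}
\item[(i)] Let $d$ be scattering data on $\RR\times\sph^2$. Suppose that for some smooth path of parameters $\pp(x)$ with $\pp(0)=\pp_0$,
\begin{equation}\label{small}
|\pa^{\le N_0}(d-d_{\pp(x)})|+|\pa^{\le N_0}\pp'(x)|\le\eps\,w(x),\qquad\eps\le\eps_0 .
\end{equation}
Then the development of $d$ is the union of a slab between $\Sigma^+$ and a spacelike cylinder $\Sigma_0=\{UV=1\}$, and of a region $\{U,V>0,\ UV\le1\}\times\sph^2_{\hat y}$ on which
\begin{equation}\label{kruskal}
g=-f\,\de U\de V+\gamma_{AB}(\de\hat y^A+B^A\de V)(\de\hat y^B+B^B\de V).
\end{equation}
The metric extends as a continuous Lorentzian metric to $\mc C^+=\{V=0\}$ and $\ol{\mc C}^+=\{U=0\}$, including their intersection.
\item[(ii)] Let $d$ be scattering data on any manifold with an end $[0,\infty)\times\sph^2$ on which $|\pa^{\le N_0}(d-d_{\pp_0})|\le Cw(x)$. No smallness is assumed. Then for large $U_0$ the development contains a region $\{U\ge U_0,\ V>0,\ UV\le1\}\times\sph^2$ on which \eqref{kruskal} holds, and $g$ extends continuously to $\mc C^+=\{V=0\}$.
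\end{enumerate}
In both cases the components of $g$ satisfy, for bounded $U$ and $V$,
\begin{equation}\label{derivs}
|\pa_Ug|\les\frac{w(\log U)}{U},\qquad|\pa_Vg|\les\frac{w(-\log V)}{V},\qquad|\pa_{\hat y}g|\les1 .
\end{equation}
In particular, the Christoffel symbols are locally square integrable up to the horizons if $\int e^{|x|}w^2\,\de x<\infty$.
\end{theorem}

The metric also stays close to Kerr-de Sitter and converges to it at $\iota^+$; see \eqref{estA}. The two ends in (i) may have different parameters.

\begin{remark}
No rate of decay is needed in (i). Let $a_j$ be the supremum of the left hand side of \eqref{small} over $j\le x\le j+1$. If $\sum_ja_j$ is small, then \eqref{small} holds with $w$ proportional to $\sum_ja_je^{-\nu|x-j|}$. The hypothesis is thus smallness in a translation invariant $L^1$ norm.
\end{remark}

\begin{remark}
Our starting point is the work of Bernhardt \cite{Ber} on the linear wave equation on Schwarzschild-de Sitter, which builds on \cite{Sch15}. There, solutions are constructed from data on $\Sigma^+$, and they have finite nondegenerate energy on the horizons if the data decay like $e^{-\beta|t|}$ with $\beta>\kappa/2$. The last statement of Theorem~\ref{thm:exist} gives the same threshold for \eqref{EVE}.

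For \eqref{EVE}, the forward stability of $\mc R^+$ was proved in \cite{FS,HV24}. Backward constructions near $\Sigma^+$ are found in \cite{Fr86,GVK,Hin24}, and data with exactly Kerr-de Sitter ends are treated in \cite{Hin21}. Hintz and Vasy \cite{HV24} conjectured backward existence for exponentially decaying data, in a region that is kept away from the horizon because of the blueshift. Reaching a fixed cylinder is the soft part of our argument (Proposition~\ref{prop:slab}). The content of Theorem~\ref{thm:exist} lies in the remaining region.
\end{remark}

The second theorem says that the horizon is generically singular. Fix $\pp_0$, a weight $w$, and a manifold with an end as in (ii). Let $\mc X_w$ be the set of scattering data on it for which
\[
\|\check d\|_k=\sup_{x\ge0}\,w(x)^{-1}|\pa^{\le k}\check d|<\infty\quad\text{for all }k,\qquad\text{where }\check d=d-d_{\pp_0}.
\]
We give $\mc X_w$ the topology of these seminorms together with smooth convergence on compact sets.

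\begin{theorem}[The cosmological horizon is generically singular]\label{thm:sing}
There is an open and dense set $\mc G\subset\mc X_w$ such that the following holds for the development of every $d\in\mc G$.
\begin{enumerate}
\item[(a)] It is $C^{0,1}_{\rm loc}$-inextendible across $\mc C^+$. That is, no timelike geodesic which tends to a point of $\mc C^+$ has an endpoint in any extension with a locally Lipschitz metric.
\item[(b)] If $w(x)\gtrsim e^{-x/2}$ for $x\ge0$, then the Christoffel symbols of \eqref{kruskal} are not square integrable in any neighbourhood of any point of $\mc C^+$.
\end{enumerate}
The set $\mc G$ is also dense among the data in $\mc X_w$ with any given $h$.
\end{theorem}

The space $\mc X_w$ is infinite dimensional. For instance, $h_{\pp_0}$ is conformally flat, so one may add to $D_{\pp_0}$ the linearised Cotton-York tensor of any symmetric tensor that decays at the rate $w$ with all derivatives.

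\begin{remark}
Dafermos, Holzegel and Rodnianski \cite{DHR} constructed black holes with $\Lambda=0$ from exponentially decaying data on the event horizon and null infinity. They conjectured that sufficiently fast polynomial decay still yields a solution, and that generically the horizon is then a weak null singularity: the metric is continuous but the Christoffel symbols are not in $L^2_{\rm loc}$. For linear waves on Kerr such an instability was proved in \cite{DSR}; see \cite{AK} for a recent discussion of the conjecture.

Theorems~\ref{thm:exist} and~\ref{thm:sing} prove the corresponding nonlinear statement for scattering from $\Sigma^+$ to the cosmological horizon, for all $p>1$ and all subextremal parameters. They do not settle the conjecture of \cite{DHR} itself, which concerns the black hole exterior. Note also that (a) is independent of coordinates, whereas (b) refers to the extension \eqref{kruskal}.
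\end{remark}

\subsection{Existence of solutions up to the cosmological horizons}

Theorem~\ref{thm:exist} is proved in Section~\ref{sec:scat}. We work in a double null gauge with time function $s=-\frac12\log UV$, so that the horizons lie at $s=\infty$. The proof combines two estimates, neither of which closes by itself.

The first is an energy estimate with $N$ derivatives. It ignores the null structure and allows growth like $e^{qs}$, but $q$ does not depend on $N$. The second is a pointwise estimate along null curves. It uses the null structure and loses angular derivatives, but the terms responsible carry a factor $e^{-2s}$. When $N$ is large, interpolation between the two recovers the lost derivatives at the cost of a factor $e^{\delta s}$ with $\delta$ small.

\begin{remark}
This use of interpolation comes from work on stable Big Bang formation; see \cite{FRS} and the papers of Rodnianski and Speck cited there. After time reversal, the region $s\ge0$ resembles a neighbourhood of the Kerr Cauchy horizon. Its $C^0$-stability was proved by Dafermos and Luk \cite{DL}, using the renormalised estimates of \cite{Luk}. Our argument needs many more derivatives than theirs, but it avoids renormalised and elliptic estimates, and it does not use their results.
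\end{remark}

\subsection{The blueshift instability}

Theorem~\ref{thm:sing} is proved in Section~\ref{sec:sing}. Near $\iota^+$, the radiation that travels parallel to $\mc C^+$ is to leading order a linear and translation invariant function of the data. We show by geometric optics for the Teukolsky equation that this function is nontrivial on every generator. Adding a sparse sequence of small TT tensors to $D$ then forces the radiation to have size $w$. Finally we find loops of length $O(V)$ whose holonomy has size $w(-\log V)\gg V$, which a Lipschitz metric does not allow.

\begin{remark}
The use of translation invariance together with nontrivial transmission follows \cite{DSR}. Holonomy as an obstruction to Lipschitz extensions is due to Sbierski \cite{Sb22}, and the formulation of (a) is taken from \cite{Sb24}. For inextendibility across the Cauchy horizon inside black holes with $\Lambda=0$, see \cite{Sb24,LS,Gur,OAI}.
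\end{remark}

\subsection{Black holes from scattering data}

Fast decay overcomes the blueshift to all orders. In Section~\ref{sec:bh} we use the mechanism of \cite{DHR} to continue such solutions through the cosmological horizon.

\begin{theorem}[Black holes from infinity]\label{thm:bh}
Let $d$ be as in Theorem~\ref{thm:exist}(ii), and suppose that all derivatives of $d-d_{\pp_0}$ decay faster than every exponential. Then there is a smooth solution of \eqref{EVE} which has scattering data $d$ near $\iota^+$ and contains a black hole exterior with a future complete event horizon. In the exterior the metric converges superexponentially to the Kerr-de Sitter metric with parameters $\pp_0$.
\end{theorem}

\section{Geometry of the Kerr-de Sitter family and the double null gauge}\label{sec:geom}

\subsection{Kerr-de Sitter spacetime}

In Boyer-Lindquist coordinates the metric is
\[
-\frac{\Delta}{\Xi^2\varrho^2}(\de t-a\sin^2\theta\,\de\varphi)^2+\frac{\varrho^2}{\Delta}\de r^2+\frac{\varrho^2}{\Delta_\theta}\de\theta^2+\frac{\Delta_\theta\sin^2\theta}{\Xi^2\varrho^2}\big(a\,\de t-(r^2+a^2)\de\varphi\big)^2,
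\]
where
\[
\Delta=(r^2+a^2)(1-\tfrac\Lambda3r^2)-2mr,\quad\Delta_\theta=1+\tfrac\Lambda3a^2\cos^2\theta,\quad\Xi=1+\tfrac\Lambda3a^2,\quad\varrho^2=r^2+a^2\cos^2\theta .
\]
It is \emph{subextremal} if $m>0$ and $\Delta$ has four distinct real roots. The two largest are $r_{\mc H}<r_{\mc C}$, and $\mc R^+=\{r>r_{\mc C}\}$. Put $x=\kappa t$, and let $y\in\sph^2$ have polar coordinates $(\theta,\varphi-at/(r_{\mc C}^2+a^2))$. Then $\pa_x$ generates the cosmological horizons with unit surface gravity. The parameter $\pp$ consists of $m$, $a$, and a rotation of $\sph^2$ that positions the axis.

The metric $r^{-2}g$ is smooth up to $\Sigma^+=\{1/r=0\}$ and induces the data $d_\pp$. The metric $h_\pp$ is locally conformally flat, since in Boyer-Lindquist coordinates it does not involve $m$, and $m=0$ is de Sitter space.

Near the horizons we use metrics of the form
\begin{equation}\label{gauge}
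g=\Omega^2(-\de s^2+\de x^2)+\gamma_{AB}(\de y^A-b^A\de x)(\de y^B-b^B\de x),
\end{equation}
where $s$ increases towards the past. We set
\begin{gather*}
u=s-x,\quad v=s+x,\quad U=e^{-u},\quad V=e^{-v},\quad f=e^{2s}\Omega^2,\\
Y=\pa_x+b,\qquad L=\pa_s+Y,\qquad\ul L=\pa_s-Y .
\end{gather*}
Any metric takes this form near a spacelike cylinder $\Sigma_0$ with coordinates $(x,y)$. One takes optical functions with $-u=v=x$ on $\Sigma_0$, and transports $y$ along $L+\ul L$.

\begin{lemma}\label{lem:kds}
A neighbourhood of the horizons in $\mc R^+$ has the form \eqref{gauge} on $\{s\ge0\}$, with the same Killing field $\pa_x$. The quantities $\log f$, $\gamma$, $\gamma^{-1}$ and $e^{2s}b$ are smooth functions of $e^{-2s}\in[0,1]$, $y$ and $\pp$.
\end{lemma}

\begin{proof}
The Killing field $\pa_x$ vanishes on the bifurcation sphere $S_0$ and boosts its normal planes at unit rate. Choose null normals to $S_0$, and let $U$ and $V$ be the corresponding affine parameters on $\mc C^+$ and $\ol{\mc C}^+$. Extend each as an optical function with level sets transversal to that horizon. Then $\pa_xU=U$ and $\pa_xV=-V$ near $S_0$. The flow of $\pa_x$ therefore extends $U$ and $V$ to the set where $UV$ is at most a small constant, which we rescale to be $1$.

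The normal exponential map of $S_0$ gives invariant angular coordinates $y'$, and a smooth invariant function is a smooth function of $(UV,y')$. The fields $L$ and $\ul L$ are smooth and invariant, and vanish on $S_0$. Hence their angular components are $UV$ times smooth functions. On invariant functions we get $L+\ul L=-4UV(\pa_{UV}+c^A\pa_{y'^A})$ with $c$ smooth. Transporting $y'$ from $UV=0$ along the field in brackets defines $y$.
\end{proof}

The coordinate $x$ of Lemma~\ref{lem:kds} differs from $\kappa t$ by an invariant function. We use the same letter for both.

\subsection{The null structure equations}

Let $\chi,\ul\chi,\eta,\ul\eta$ be the Ricci coefficients, and $\alpha,\beta,\rho,\sigma,\ul\beta,\ul\alpha$ the Weyl components, of the null pair $L/\Omega$, $\ul L/\Omega$, as in \cite[Chapter~1]{Chr}. Let $\sn$ and $K$ be the connection and the Gauss curvature of $\gamma$. Put
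\[
X=\Omega\chi=\tfrac12\mc L_L\gamma,\qquad\omega=L\log\Omega,\qquad P=(X,\omega+1),
\]
and define $\ul X,\ul\omega,\ul P$ in the same way with $\ul L$. The symbol $*$ stands for a linear combination of contractions with constant coefficients. A solution of \eqref{EVE} satisfies
\begin{align}
\eta+\ul\eta&=2\sn\log\Omega,\qquad\pa_sb=\tfrac12[\ul L,L]=\Omega^2(\eta-\ul\eta)^\sharp,\label{eq:b}\\
\sn_LX&=2\omega X-X\times X-\Omega^2\alpha,\label{eq:LX}\\
\sn_L\eta&=-X\cdot(\eta-\ul\eta)-\Omega\beta,\label{eq:eta}\\
\ul L\omega&=\Omega^2\big(2\eta\cdot\ul\eta-|\ul\eta|^2-\rho+\tfrac\Lambda3\big),\label{eq:om}\\
\sn_{\ul L}X&=-\tfrac12(\tr\ul X)X-\tfrac12(\tr X)\ul X+\Omega^2\big(2\,\mathrm{sym}\sn\eta+2\eta\otimes\eta+(\Lambda-K)\gamma\big),\label{eq:LbX}\\
\Omega\beta&=\sn\tr X-\dv X+X\cdot\ul\eta-(\tr X)\ul\eta,\label{eq:cod}\\
\Omega^2\rho&=X*\ul X+\Omega^2(\tfrac\Lambda3-K),\qquad\Omega^2\sigma=X*\ul X+\Omega^2\,\mathrm{curl}\,\eta,\label{eq:gauss}\\
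(\sn_{\ul L}+\tfrac12\tr\ul X)(\Omega^2\alpha)&=X*\Omega^2(\rho,\sigma)+\Omega^2\big(\sn\hat\otimes(\Omega\beta)+(\eta,\ul\eta)*\Omega\beta\big),\label{eq:al}
\end{align}
together with the conjugate equations, in which $L$ and $\ul L$ are exchanged. These are the equations of \cite{Chr}, with the terms that come from the constant curvature part of the Riemann tensor added.

\subsection{A symmetric hyperbolic system}

Let $e:(T\sph^2,\mathring\gamma)\to(T\sph^2,\gamma)$ be the bundle isometry from the round metric which is positive symmetric at $s=0$ and parallel along $\pa_s$. Through $e$ we regard tensors on the spheres as sections of fixed bundles over $\sph^2$, with the round connection $\rn$. Then
\[
\sn_Z=\rn_Z+A(Z)\,\mathsf J,\qquad A(\pa_s)=0,
\]
where $\mathsf J$ generates rotations and $A$ is a spacetime $1$-form. Let $e_1,e_2$ be the image of a local round orthonormal frame, and put $E=\Omega e$ and $E_a=\Omega e_a$. We collect the rescaled connection and curvature in
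\[
\Gamma=\big(X,\ul X,\omega,\ul\omega,\Omega\eta,\Omega\ul\eta,A(Y),A(E_a)\big),\qquad\mathsf W=\Omega^2(\alpha,\beta,\rho,\sigma,\ul\beta,\ul\alpha),\qquad\Phi=(\Omega,\Gamma,\mathsf W).
\]

\begin{lemma}\label{lem:system}
A solution of \eqref{EVE} of the form \eqref{gauge} satisfies
\begin{align}
\pa_s\Phi&=J^0(\pa_x+\rn_b)\Phi+J^a\rn_{E_a}\Phi+Q(\Phi),\label{sys1}\\
\pa_sE_a&=\tfrac12(\omega+\ul\omega)E_a-\tfrac12(X+\ul X)_{ac}E_c,\qquad\pa_sb=\Omega(\eta-\ul\eta)_aE_a .\label{sys2}
\end{align}
Here $J^0$ and $J^a$ are constant and symmetric for a suitable inner product, $\|J^0\|\le1$, and $Q$ is a quadratic polynomial with constant coefficients.
\end{lemma}

\begin{proof}
Since $e_a$ is parallel along $\pa_s$, we have $[\pa_s,e_a]=-\frac12(X+\ul X)_{ac}e_c$. Also $\pa_s\Omega=\frac12(\omega+\ul\omega)\Omega$. With \eqref{eq:b} this gives \eqref{sys2}.

Consider the orthonormal frame $(\pa_s/\Omega,Y/\Omega,e_1,e_2)$. Its rotation coefficients relative to $\rn$, and the frame derivatives of $\log\Omega$, become linear functions of $\Gamma$ when multiplied by $\Omega$. The Bianchi equations for the electric and magnetic parts of the Weyl tensor are symmetric hyperbolic, with speeds at most that of light. Multiplying them by $\Omega^3$ gives \eqref{sys1} for $\mathsf W$, with lower order term $\Gamma*\mathsf W$.

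Equations \eqref{eq:LX}--\eqref{eq:om} and their conjugates give \eqref{sys1} for the first six entries of $\Gamma$, with $J^0=\mp1$ and $J^a=0$. Finally, for $Z=Y$ or $Z=E_a$,
\[
\pa_s(A(Z))=\de A(\pa_s,Z)+A([\pa_s,Z]).
\]
By the Gauss formula for the subbundle tangent to the spheres, the first term is a component of $\mathsf W$ plus $\Gamma*\Gamma$. The second is $\Gamma*\Gamma$ by \eqref{sys2}.
\end{proof}

The normal parts of $\nabla_Le_a$ and $\nabla_{\ul L}e_a$ are $\ul\eta_aL$ and $\eta_a\ul L$. So for $Z=Y$ the last formula has the more precise form
\begin{equation}\label{eq:A}
\pa_s(A(Y))=\text{const}\cdot\Omega^2\sigma+\Omega^2\big(\eta*\ul\eta+(\eta-\ul\eta)_aA(e_a)\big).
\end{equation}

\begin{remark}[Continuation]\label{rmk:cont}
Suppose a solution exists for $s<s_*$ in the domain of dependence of a compact piece of $\Sigma_0$, whose slices have $x$-length at least $1$. If $\Phi,E,b$ are bounded in $C^1$, then energy estimates for \eqref{sys1}--\eqref{sys2} bound all their derivatives, and $\Omega$ and $E$ remain invertible. The metric then extends smoothly to $s=s_*$. Local existence for \eqref{EVE} and for the eikonal equation continues it beyond $s_*$ in the form \eqref{gauge}. Thus we only need a priori estimates for actual solutions of \eqref{EVE}.
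\end{remark}

Given a path $\pp(x)$ and a quantity $F$, let $F_*(s,x,y)$ be the value of $F$ in the Kerr-de Sitter metric with parameters $\pp(x)$, and write
\[
\check F=F^\vee=F-F_* .
\]
The starred quantities solve the equations above with $\pa_x$ omitted. Let $\Phi_\infty$ be the constant with $\omega=\ul\omega=-1$ and all other entries zero. Lemma~\ref{lem:kds} and the equations give, with all derivatives,
\begin{equation}\label{bg}
\begin{gathered}
\eta_*,\ \ul\eta_*=O(1),\qquad\Phi_*-\Phi_\infty,\ E_*=O(e^{-s}),\\
P_*,\ \ul P_*,\ b_*,\ A(Y)_*,\ \mathsf W_*=O(e^{-2s}).
\end{gathered}
\end{equation}
Under \eqref{small}, an $x$-derivative improves each of these bounds by a factor $\eps w(x)$.

\section{Scattering for the Einstein equations on the expanding region}\label{sec:scat}

In this section we prove Theorem~\ref{thm:exist}. We first solve from $\Sigma^+$ to $\Sigma_0=\{s=0\}$, then solve on $\{s\ge0\}$, and finally construct the extension. The path $\pp$ always stays in a small neighbourhood of $\pp_0$. Until Section~\ref{sec:ext}, implicit constants do not depend on the weight.

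\subsection{From the future boundary to a spacelike cylinder}

\begin{proposition}\label{prop:slab}
For each $k$ there is $k'$, and for each $s_1\ge0$ there are then $l,\eps_1>0$, with the following property. Suppose that \eqref{small} holds with $k'$ derivatives and $\eps\le\eps_1$ within distance $l$ of an interval $I$. Then the development of $d$ contains $\{0\le s\le s_1,\ x\in I\}$ in the form \eqref{gauge}, and there
\[
|\pa^{\le k}(\check\Phi,\check E,\check b)|\les_{k,s_1}\eps w(x).
\]
If $\pp$ is constant, then, with $k$ derivatives,
\begin{equation}\label{lin}
\check\Phi=\mc S\check d+O_{k,s_1}(\eps^2w^2).
\end{equation}
Here $\mc S$ is linear, commutes with translations in $x$, and satisfies $|\pa^{\le k}\mc S\check d|\les_{k,s_1}\|\check d\|_{C^{k'}([x-l,x+l]\times\sph^2)}$.
\end{proposition}

\begin{proof}
We use Cauchy stability in the following standard form. Take a smooth solution of a quasilinear symmetric hyperbolic system on a compact lens-shaped domain. Smooth data which are close to its data in a fixed high norm launch a smooth solution on the whole domain. This solution is a $C^2$ function of the data and the coefficients, with a fixed loss of derivatives. This follows from the local theory \cite{Kato} and energy estimates for first and second differences. We apply it to three systems in turn.

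The first is Friedrich's conformal system in a conformal Gaussian gauge; see \cite{Fr86,VK}. It is symmetric hyperbolic and regular at $\Sigma^+$. Its initial values are differential expressions in $d$ and an $h$-orthonormal frame, and $D$ enters only the initial rescaled Weyl tensor. If $D$ is TT, its solution solves \eqref{EVE} in the domain of dependence. We obtain the frame by the Gram-Schmidt process from a fixed $x$-independent frame on $\RR\times\sph^2\simeq\RR^3\setminus\{0\}$. For the data $d_\pp$ the solution is independent of $x$. It exists for a short time and is Kerr-de Sitter by uniqueness.

The part of Kerr-de Sitter between the last slice of this evolution and $\{s=1\}$ is compact modulo translations. We identify these slabs for nearby $\pp$ by diffeomorphisms which commute with translations and respect the coordinates near both boundaries. The second system is \eqref{EVE} on this slab in wave map gauge, with target metric $g_{\pp(x)}$. The values of $\Phi,E,b$ on $\Sigma_0$ are smooth functions of a finite jet of its solution. The third system is \eqref{sys1}--\eqref{sys2} for $0\le s\le s_1$, together with Remark~\ref{rmk:cont}.

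All three systems have finite speed of propagation, so the solution near $x=x_1$ depends only on the data in $|x-x_1|\le l$. There the data and the coefficients differ from those of the constant parameter $\pp(x_1)$ by $O(\eps w(x_1))$. Cauchy stability applies, with constants that are independent of $x_1$ by translation invariance. The local solutions agree on overlaps by uniqueness. The three systems can be solved whether or not $D$ is TT, and we let $\mc S$ be the derivative of the composite solution map at $d_\pp$.
\end{proof}

The main step is the next proposition. We write
\[
w_+=w(x+s)=w(v),\qquad w_-=w(x-s)=w(-u).
\]

\begin{proposition}\label{prop:main}
There are $N=N(\nu)$ and $\eps_2>0$ with the following property. Let $I$ be $\RR$ or a half-line. Let smooth Cauchy data for \eqref{EVE} be given on $\{s=0,\ x\in I\}$, with
\[
|\pa^{\le N}(\check\Phi,\check E,\check b)|+|\pa^{\le N}\pp'|\le\eps w,\qquad\eps\le\eps_2 .
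\]
Then the solution exists in the form \eqref{gauge} on $\mc D=\{s\ge0,\ [x-s,x+s]\subset I\}$. It satisfies
\begin{gather}
|\check\Phi|\les\eps,\qquad|\check f|+|\check\gamma|\les\eps\int_{x-s-1}^{x+s+1}w,\qquad|\pa^{\le3}\check b|\les\eps w(x),\label{estA}\\
|\sn^{\le2}\check P|+|(\Omega^2\alpha)^\vee|\les\eps w_+,\qquad|\sn^{\le2}P|\les\eps w_++e^{-2\nu s},\label{estB}\\
|\sn_{\ul L}\check X|\les\eps w_-|\check X|+\eps e^{-\mu s}w_+,\label{estC}
\end{gather}
and the conjugate estimates, in which $w_+$ and $w_-$ are exchanged.
\end{proposition}

It is enough to prove uniform estimates when $I$ is compact and $s\le(|I|-1)/2$. Put
\[
\ww=\min\{1,e^{\nu s}w(x)\}.
\]
By \eqref{weight}, $\ww$ is nondecreasing along $\pa_s$, $L$ and $\ul L$, and
\begin{equation}\label{wfacts}
w,\ w_\pm\ \le\ \ww\ \le\ e^{2\nu s}w_\pm .
\end{equation}
Moreover $w_+$ is constant along $\ul L$, and has $\de s$-integral at most $1$ along $L$ and $\pa_s$. The conjugate statement holds for $w_-$. We make the bootstrap assumptions
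\begin{gather}
|\check P|\le M\eps w_+,\qquad|\check{\ul P}|\le M\eps w_-,\tag{B1}\label{B1}\\
|\check\Phi|+|\pa^{\le1}\check b|\le M\eps\,\ww,\tag{B2}\label{B2}\\
|\pa\check\Phi|+e^s|\pa^{\le1}\check E|\le M\eps\,e^{s/4}.\tag{B3}\label{B3}
\end{gather}
The constants will be chosen in the order $N$, $M$, $\eps_2$. Implicit constants may depend on $N$ but not on $M$, and $M\eps$ is small.

\subsection{Energy estimate for the backward problem}

\begin{lemma}\label{lem:energy}
There is a constant $q\ge3$, independent of $N$, such that on every unit interval $I_1\ni x_1$ of a slice,
\[
e^s\|(\check\Phi,\check E,\check b)\|_{H^N(I_1\times\sph^2)}\les\eps\,e^{qs}w(x_1).
\]
\end{lemma}

\begin{proof}
Let $H=(E,b)$, write \eqref{sys2} as $\pa_sH=\Phi*E$, and let $\mc A=J^0(\pa_x+\rn_b)+J^a\rn_{E_a}$. Subtracting the equations for the starred quantities gives
\begin{align*}
(\pa_s-\mc A)\check\Phi&=Q'(\Phi_\infty)\check\Phi+(\Phi_*-\Phi_\infty)*\check\Phi+\check\Phi*\check\Phi+\check H*\rn\Phi_*+J^0\pa_x\Phi_*,\\
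\pa_s\check H&=\Phi_\infty*\check E+(\Phi_*-\Phi_\infty)*\check E+\check\Phi*E_*+\check\Phi*\check E .
\end{align*}
Put $Z=(\check\Phi,e^{s/2}\check H)$, and use on each slice the norm
\[
\|Z\|^2=\sum_{j\le N}\int e^{-4|x-x_1|}|\pa^jZ|^2 .
\]
The Moser product and commutator inequalities hold on unit intervals, and hence for this norm. We commute with $\pa^j$, $j\le N$, and list the contributions to $\frac{\de}{\de s}\|Z\|$.

The terms with $\Phi_\infty$ have constant coefficients and commute with $\pa^j$. Together with the derivatives of $e^{s/2}$ and $e^{-4|x-x_1|}$, they contribute at most $(q-2)\|Z\|$, with $q$ independent of $N$. The boundary terms are nonpositive because $\|J^0\|\le1$.

The terms containing $\Phi_*-\Phi_\infty$, $\rn\Phi_*$ or $H_*$, including those from $\mc A$, contribute $C_Ne^{-s/2}\|Z\|$ by \eqref{bg}. The quadratic terms contribute $C_N(\|\check\Phi\|_\infty+e^{s/2}\|\check E\|_\infty)\|Z\|\le C_NM\eps\|Z\|$. The part of $\mc A$ with coefficients $\check H$ contributes, through its divergence and the commutator,
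\[
C_N\big(\|\check H\|_{C^1}\|\check\Phi\|+\|\check\Phi\|_{C^1}\|\check H\|\big)\le C_NM\eps\,(1+e^{s/4}e^{-s/2})\|Z\| .
\]
The source $\pa_x\Phi_*$ contributes $C_N\eps w(x_1)$. Altogether
\[
\frac{\de}{\de s}\|Z\|\le(q-2+C_NM\eps+C_Ne^{-s/2})\|Z\|+C_N\eps w(x_1).
\]
Initially $\|Z\|\les\eps w(x_1)$. If $C_NM\eps\le1$, Gr\"onwall's inequality gives $\|Z\|\les\eps e^{(q-1)s}w(x_1)$.
\end{proof}

\subsection{Pointwise estimates: proof of Proposition~\ref{prop:main}}

Let $\delta\in(0,1)$ be small, take $N\ge7q/\delta$, and set
\[
\eps'=M^{1-7/N}\eps,\qquad\eps''=\eps'+M^2\eps^2 .
\]
Below, $c$ is an absolute constant which is increased finitely many times. We fix $\delta$ so that $c\delta\le\mu$ for its final value. Recall that $\mu\le\frac14$.

On $I_1\times\sph^2$ we have $\|F\|_{C^5}\les\|F\|_{H^7}\les\|F\|_{L^2}^{1-7/N}\|F\|_{H^N}^{7/N}$. Let $F$ be a component of $(\Phi,E,b)$, possibly multiplied by $e^s$. Lemma~\ref{lem:energy} then gives the implication
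\begin{equation}\label{interp}
|\check F|\les M\eps\,e^{c\delta s}\ww\quad\Longrightarrow\quad|\pa^{\le5}\check F|\les\eps'e^{(c+1)\delta s}\ww .
\end{equation}
It gains five derivatives, and it also improves $M\eps$ to $\eps'$.

We call $F$ \emph{tame} if $|\pa^{\le3}F_*|\les1$ and $|\pa^{\le3}\check F|\les\eps'e^{c\delta s}\ww$. Sums and products of tame quantities are tame. We write $\Err$ for any term with $|\pa^{\le3}\Err|\les\eps'e^{-(2-c\delta)s}\ww$. By \eqref{wfacts} and the choice of $\delta$,
\begin{equation}\label{err}
|\pa^{\le3}\Err|\les\eps'\min\{e^{-\mu s}w_+,\ e^{-\mu s}w_-,\ e^{-s}w(x)\}.
\end{equation}

\emph{Step 1: the metric.} By \eqref{B2}, the implication \eqref{interp} applies to $\Phi$ and $b$. The quantities $e^s\Omega$ and $e^sE$ solve linear equations in $s$ whose coefficients are linear in $P$ and $\ul P$. These are integrable in $s$ by \eqref{B1} and \eqref{bg}. Hence
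\begin{equation}\label{frame}
e^s(|\check\Omega|+|\check E|)\les M\eps\int_{x-s-1}^{x+s+1}w\les M\eps\min\{1,e^{\delta s}\ww\}.
\end{equation}
So $e^s\Omega$ and $e^sE$ have bounded inverses, and \eqref{interp} applies to them. This proves \eqref{B3} with $C\eps'$ in place of $M\eps$. It also shows that $f$, $A(e_a)$, $K$, and the first two $\sn$-derivatives of $\log\Omega$, $X$ and $\ul X$ are tame. In particular $(\Omega^2F)^\vee=\Err$ whenever $F$ is tame.

\emph{Step 2: the torsion.} Using \eqref{eq:cod} and \eqref{eq:b}, we rewrite \eqref{eq:eta} as
\begin{equation}\label{eta2}
\sn_L\eta+X\cdot\eta+(\tr X)\eta=\dv X-\sn\tr X+2\tr X\,\sn\log\Omega .
\end{equation}
The right hand side is tame. Subtracting the starred equation produces the additional terms $\check X*\eta_*$ and $(\pa_x+\rn_{\check b}+A(Y)^\vee\mathsf J)\eta_*$. Therefore
\[
|\sn_L\check\eta|\les|X||\check\eta|+M\eps\,e^{c\delta s}\ww .
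\]
Since $|X|$ is integrable along $L$, we get $|\check\eta|\les M\eps e^{c\delta s}\ww$. Now \eqref{interp} applies to $e^s\Omega\eta$, and likewise to $e^s\Omega\ul\eta$. Thus $\eta$, $\ul\eta$, $\Omega\beta$, $\Omega\ul\beta$ and their first $\sn$-derivatives are tame.

The entries $\Omega$, $\Omega\eta$, $\Omega\ul\eta$, $A(E_a)$, $\Omega^2\beta$, $\Omega^2\ul\beta$ of $\Phi$ are $e^{-s}$ times tame quantities. They therefore satisfy \eqref{B2} with $C\eps'$. By \eqref{eq:b} we have $\pa_s\check b=\Err$, so $|\pa^{\le3}\check b|\les\eps'w(x)$ by \eqref{err}.

\emph{Step 3: the second fundamental forms.} By \eqref{bg}, $(X*\ul X)^\vee=\check X*\check{\ul X}+\Err$, and $(\pa_x+\rn_{\check b}+A(Y)^\vee\mathsf J)P_*=\Err$. Hence \eqref{eq:om}, \eqref{eq:LbX} and \eqref{eq:gauss} give
\begin{equation}\label{transport}
\sn_{\ul L}\check P=\check X*\check{\ul X}+\Err .
\end{equation}
The right hand side is $O((M^2\eps^2w_-+\eps'e^{-\mu s})w_+)$. Along $\ul L$ the factor $w_+$ is constant and the other factor is integrable. Thus $|\check P|\les\eps''w_+$, and similarly $|\check{\ul P}|\les\eps''w_-$.

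\emph{Step 4: the remaining entries of $\Phi$.} By \eqref{eq:gauss} and \eqref{eq:A}, each of $(\Omega^2\rho)^\vee$, $(\Omega^2\sigma)^\vee$ and $\pa_sA(Y)^\vee$ has the form $\check X*\check{\ul X}+\Err$. So the first two are $O(\eps''\ww)$, and so is $A(Y)^\vee$ after integration in $s$. Equation \eqref{eq:al} now yields
\[
|\sn_{\ul L}(\Omega^2\alpha)^\vee|\les|\ul X||(\Omega^2\alpha)^\vee|+(M^2\eps^2w_-+\eps'e^{-\mu s})w_+ .
\]
Hence $|(\Omega^2\alpha)^\vee|\les\eps''w_+$, and the conjugate bound holds for $\ul\alpha$.

\emph{Step 5: closing the argument.} We have proved \eqref{B1}--\eqref{B3} with $C\eps''$ in place of $M\eps$. Choose $M$ so large that $CM^{-7/N}\le\frac14$, and then $\eps_2$ so small that $CM\eps_2\le\frac14$. The assumptions are improved, and by Remark~\ref{rmk:cont} the solution exists on $\mc D$. From now on $M$ is fixed. We have obtained \eqref{estA}, and \eqref{estC} follows from \eqref{transport}.

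To finish \eqref{estB} we commute \eqref{transport} twice, using $[\sn_{\ul L},\sn]T=\ul X*\sn T+\sn\ul X*T$. After increasing $c$, the terms with $\ul X_*$ and the terms $\sn^{\le2}\Err$ obey the bound \eqref{err}. Thus
\[
|\sn_{\ul L}\sn^{\le2}\check P|\les|\sn^{\le2}\check P||\sn^{\le2}\check{\ul P}|+\eps e^{-\mu s}w_+ .
\]
The supremum $m$ of $|\sn^{\le2}\check P|/w_++|\sn^{\le2}\check{\ul P}|/w_-$ up to a given time therefore satisfies $m\les\eps+m^2$. By continuity $m\les\eps$. Finally $|\sn^{\le2}P_*|\les e^{-(2-c\delta)s}\le e^{-2\nu s}$. \qed

\subsection{Extension to the cosmological horizons: proof of Theorem~\ref{thm:exist}}\label{sec:ext}

In case (i), Propositions~\ref{prop:slab} and~\ref{prop:main} give the solution on $\{s\ge0\}$. This exhausts the development. Indeed, if a past directed timelike curve left our spacetime at a point $p$ of the development, then $s\to\infty$ along it, and $J^+(p)\cap\Sigma_0$ would not be compact.

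In case (ii), replace $w$ by $w(x_0)e^{-\nu(x_0-x)}$ for $x<x_0$, and divide by the integral $I_0$ of the resulting function. This is again a weight. With it, \eqref{small} holds for $x\ge x_0$ with $\eps=\|\check d\|_{N_0}I_0$, which tends to $0$ as $x_0\to\infty$. So both propositions apply on a half-line. In terms of the original weight, their estimates hold with $\eps w$ replaced by $\|\check d\|_{N_0}w$.

It remains to construct the extension. Integrate $\pa_s\gamma=X+\ul X$ and $\pa_s\log f=\omega+\ul\omega+2$, together with two angular derivatives. By \eqref{estB}, $\gamma$, $\gamma^{-1}$ and $\log f$ are bounded in $C^2(\sph^2)$. Equation \eqref{eta2}, commuted once, then shows that $\eta$ and $\ul\eta$ are bounded in $C^1(\sph^2)$. Also
\begin{equation}\label{bint}
|\pa^{\le3}b|\les e^{-2s}+w(x)
\end{equation}
is integrable along $L$ and $\ul L$. So the flows of $L$ and $\ul L$ induce diffeomorphisms between the spheres which are uniformly bounded in $C^3$, as are their inverses.

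Fix a cone $\{u=u_0\}$ in $\mc D$, and let $U_0=e^{-u_0}$. Choose smooth angular coordinates $\hat y$ with $L\hat y=0$ on this cone and $\ul L\hat y=0$ everywhere. Then $g$ has the form \eqref{kruskal}, with $\ul L=2\pa_u$ and $L=2\pa_v+2VB$. By \eqref{eq:b},
\begin{equation}\label{eq:B}
\pa_UB=-\tfrac12f(\eta-\ul\eta)^\sharp,\qquad B|_{U=U_0}=0 .
\end{equation}

We now restrict to bounded $U$ and $V$, and let constants depend on this set and on $w$. The angular bounds above persist in the coordinates $\hat y$, and $B$ is bounded in $C^1(\sph^2)$ by \eqref{eq:B}. (For $V>1/U_0$ we integrate \eqref{eq:B} from a compact part of $\Sigma_0$.) By \eqref{weight},
\begin{equation}\label{lowerw}
V+e^{-2\nu s}\les V^\nu\les w(v).
\end{equation}
Hence $|\sn^{\le2}P|\les w(v)$, and likewise $|\sn^{\le2}\ul P|\les w(-u)$.

Let $T$ be any of $\gamma,\log f,\eta,\ul\eta$. We have $\mc L_L\gamma=2X$, $L\log f=2(\omega+1)$ and $\mc L_L(\eta+\ul\eta)=2\sn\omega$. With \eqref{eta2} this gives $|\mc L_LT|\les w(v)$, and in the same way $|\mc L_{\ul L}T|\les w(-u)$. Since $|\mc L_{VB}T|\les V$,
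\[
|\pa_uT|\les w(-u),\qquad|\pa_vT|\les w(v),\qquad|\pa_{\hat y}T|\les1 .
\]
These are the bounds \eqref{derivs} for $f$ and $\gamma$. They follow for $B$ by differentiating \eqref{eq:B}. The right hand sides of \eqref{derivs} are integrable in $U$ and $V$ respectively, so $f,\gamma,B$ are uniformly continuous and extend to $UV=0$. The extension is Lorentzian because $\log f$ and $\gamma^{-1}$ are bounded. The last claim follows from $\int V^{-2}w(v)^2\de V=\int e^vw(v)^2\de v$ and its conjugate. \qed

\section{Generic singularity of the cosmological horizon}\label{sec:sing}

In this section we prove Theorem~\ref{thm:sing}. The parameters equal $\pp_0$, and $d_{\pp_0}=(h_*,D_*)$. We write $\mc S_X$ for the $X$-component of the operator $\mc S$ in \eqref{lin}.

\subsection{The radiation field of a linearised solution}

\begin{lemma}\label{lem:rad}
Let $\dot D$ be a smooth, compactly supported TT tensor for $h_*$. Then the limit
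\[
G[\dot D](v,y)=\lim_{s\to\infty}\mc S_X(0,\dot D)(s,v-s,y)
\]
exists uniformly, and $|G[\dot D]|\les e^{-\nu|v|}$. For every $y_0\in\sph^2$ there is such a $\dot D$, supported in an arbitrarily small ball, with $G[\dot D](\cdot,y_0)\not\equiv0$.
\end{lemma}

\begin{proof}
\emph{Step 1: the limit.} Apply Section~\ref{sec:scat} to the scattering data $(h_*,D_*+\eps\dot D)$, with $w$ a multiple of $e^{-\nu|x|}$. Divide \eqref{estA}--\eqref{estC} by $\eps$ and let $\eps\to0$. For $\dot\Phi=\mc S(0,\dot D)$ we obtain, using \eqref{bg},
\[
|\dot\Phi|\les1,\qquad|\rn^{\le1}\dot X|\les e^{-\nu|v|},\qquad|(\pa_s-\pa_x)\dot X|\les e^{-\mu s-\nu|v|}.
\]
This proves the first claim. Linearising \eqref{eq:LX} gives
\begin{equation}\label{lina}
(\Omega^2\alpha)^{\textstyle\cdot}=-2(\pa_v+1)\dot X+O(e^{-2s}).
\end{equation}

\emph{Step 2: the Teukolsky scalar.} Let $\ell$ be the principal null direction of Kerr-de Sitter that is tangent to $\ol{\mc C}^+$. Let $\psi$ be the linearisation of the extreme Weyl scalar $W(\ell,m,\ell,m)$. It is invariant under infinitesimal changes of coordinates and of tetrad, and it solves the Teukolsky equation \cite{STU}. This is a linear wave equation, whose coefficients in a regular tetrad are smooth across the horizons.

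The equation is also regular at $\Sigma^+$. Indeed, with $\ell r=1$ it reads
\[
\Big[\Delta^{-2}\pa_r\Delta^3\pa_r-10\Lambda r^2-\frac{\Xi^2}{\Delta}\mathsf K^2\pm2\Xi\Big(\frac{\Delta'}{\Delta}\mathsf K-4r\pa_t\Big)+\mathsf S\Big]\psi=0,\qquad\mathsf K=(r^2+a^2)\pa_t+a\pa_\varphi,
\]
where the operator $\mathsf S$ does not involve $r$; see \cite[(3.7)]{STU}. Put $z=1/r$, $\psi=z^5\tilde\psi$ and $\tilde\Delta=z^4\Delta=-\frac\Lambda3+O(z^2)$. After division by $z^5$, the first two terms become
\[
\tilde\Delta\pa_z^2\tilde\psi+3\tilde\Delta'(\pa_z+5z^{-1})\tilde\psi-(30\tilde\Delta+10\Lambda)z^{-2}\tilde\psi .
\]
These coefficients, and those of the other terms, are smooth at $z=0$. So $\tilde\psi$ solves a regular wave equation for $r^{-2}g$, with compactly supported Cauchy data on $\Sigma^+$. In particular $\psi$ extends smoothly across the horizons.

Normalise $\ell$ so that $\ell=L$ on $\ol{\mc C}^+\cap\{V>0\}$. For bounded $v$ the principal tetrad then differs from the regular frame $(L,\Omega^{-2}\ul L,e_a)$ by a null rotation of size $O(U)$, up to transformations fixing $\ell$. As $\Omega\sim U^{1/2}$ and $\dot{\mathsf W}$ is bounded, $\psi=(\Omega^2\alpha)^{\textstyle\cdot}(m,m)+O(U^{1/2})$. Letting $U\to0$ in \eqref{lina}, we find for each $y$
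\[
\psi|_{\ol{\mc C}^+}=-2(\pa_v+1)G[\dot D](m,m)
\]
in the sense of distributions in $v$. Fix a point $p$ with $V>0$ on the generator $y_0$ of $\ol{\mc C}^+$. It suffices to find $\dot D$ with $\psi(p)\ne0$. We extend $\dot D\mapsto\psi$ complex linearly. A complex $\dot D$ is enough, since we can take its real or imaginary part.

\emph{Step 3: a phase function.} Let $\mathfrak c$ be the principal null geodesic through $p$ that is transversal to $\ol{\mc C}^+$. It has affine parameter $r$ and ends at a point $p_\infty\in\Sigma^+$. Its tidal curvature vanishes, because it is a repeated principal null direction of an Einstein metric. Take a point $p'\in\mathfrak c$ slightly to the past of $p$, at $r=r'$. The Jacobi matrix of the light cone of $p'$ along $\mathfrak c$ is $(r-r')\,\mathrm{Id}$. For the metric $r^{-2}g$ it is $(1-r'/r)\,\mathrm{Id}$, which is invertible up to and including $p_\infty$. The light cones with vertices on a timelike curve through $p'$ are therefore the level sets of a smooth optical function $\phi$ near the closed segment from $p$ to $p_\infty$.

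\emph{Step 4: oscillating data.} Near $p_\infty$ choose a spinor field $\xi$ with $\nabla\phi\parallel\xi^A\bar\xi^{A'}$, and a cutoff $\zeta$ with small support and $\zeta(p_\infty)=1$. The spinor $\zeta\,\xi_A\xi_B\xi_C\xi_D$ lies in the kernel of the symbol at $\de\phi$ of the equation
\begin{equation}\label{spin2}
\nabla^{AA'}\dot\Psi_{ABCD}=0 .
\end{equation}
On $\Sigma^+$ it corresponds to a complex tracefree symmetric tensor $\mathsf D$. By the constraint part of \eqref{spin2}, $\mathsf D$ is transverse to $\de\phi|_{\Sigma^+}$. Since $h_*$ is conformally flat, the linearised Cotton-York operator takes values in TT tensors. Its symbol is invertible on transverse tracefree tensors. Applying it to $\lambda^{-3}e^{i\lambda\phi}k$ for a suitable tensor $k$ gives TT tensors
\[
\dot D_\lambda=e^{i\lambda\phi}(\mathsf D+O(\lambda^{-1})),
\]
supported in $\operatorname{supp}\zeta$, with amplitudes polynomial in $\lambda^{-1}$.

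As $h$ is not varied, neither are the conformal frame and connection on $\Sigma^+$. So on $\Sigma^+$ the variation $\dot\Psi$ of the rescaled Weyl spinor corresponds to $\dot D_\lambda$ and satisfies \eqref{spin2}, which determines its normal derivative. The Cauchy data of $\tilde\psi$ are therefore
\[
\tilde\psi=e^{i\lambda\phi}(a_0+O(\lambda^{-1})),\qquad\pa_z\tilde\psi=i\lambda e^{i\lambda\phi}(a_0\,\pa_z\phi+O(\lambda^{-1})).
\]
Here $a_0$ is a nonzero multiple of $\zeta(\xi_Ao^A)^4$, where $\ell\parallel o^A\bar o^{A'}$. We have $a_0(p_\infty)\ne0$ because the two principal directions are distinct.

By geometric optics, $\tilde\psi$ is a sum of two waves, one for each null extension of $\de\phi|_{\Sigma^+}$. Each is $O(\lambda^{-\infty})$ away from its rays. The normal of $\Sigma^+$ lies in the span of the principal directions. Hence the rays of the second wave stay near the integral curve of $\ell$ through $p_\infty$, which does not meet $\ol{\mc C}^+$. They miss $p$ if $\operatorname{supp}\zeta$ is small. The first wave has the smooth phase $\phi$ all the way to $p$. Its leading amplitude solves a homogeneous linear transport equation along $\mathfrak c$ with initial value $a_0(p_\infty)$. So $|\psi(p)|$ has a nonzero limit as $\lambda\to\infty$.
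\end{proof}

\subsection{The generic set}

For $d\in\mc X_w$ define
\[
\mc J_s(d,y)=\limsup_{v\to\infty}\frac{|\check X(s,v-s,y)|}{w(v)}=\limsup_{v\to\infty}\frac{|\mc S_X\check d\,(s,v-s,y)|}{w(v)} .
\]
The two expressions agree by \eqref{lin}. The second shows that $\mc J_s$ is continuous on $\mc X_w\times\sph^2$. By \eqref{estB}, \eqref{estC} and \eqref{bint}, for bounded $s$ and $v\to\infty$,
\[
\big|(\pa_s-\pa_x)|\check X|\big|\le\big(C\|\check d\|_{N_0}e^{-\mu s}+o(1)\big)w(v),
\]
with $C$ independent of $d$. Hence $\mc J_s$ converges locally uniformly, as $s\to\infty$, to a continuous function $\mc J$. We set
\[
\mc G=\{d\in\mc X_w:\ \mc J(d,y)>0\text{ for all }y\in\sph^2\}.
\]

\begin{proposition}\label{prop:generic}
The set $\mc G$ is open. It is dense among the data in $\mc X_w$ with any given $h$, and hence dense in $\mc X_w$.
\end{proposition}

\begin{proof}
For compact $O\subset\sph^2$, the set $\mc G_O=\{d:\mc J(d,\cdot)>0\text{ on }O\}$ is open. By compactness of $\sph^2$, it suffices to show that each $y_0$ has a compact neighbourhood $O$ for which $\mc G_O$ is dense with $h$ fixed.

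Take $\dot D$ from Lemma~\ref{lem:rad}, supported in a ball of a conformally flat chart. By continuity, $G[\dot D](\cdot,y)\not\equiv0$ for all $y$ in a compact neighbourhood $O$ of $y_0$. Let $\mc V$ be the span of $\pa_x^j\dot D$ for $0\le j\le n_0$, with $n_0$ as in Lemma~\ref{lem:TT}. For a polynomial $R\ne0$, translation invariance gives $G[R(\pa_x)\dot D]=R(\pa_v)G[\dot D]$. Since $G[\dot D]$ is integrable in $v$, the Fourier transform shows that this does not vanish identically at any $y\in O$. So $\dim\mc V=n_0+1$, and
\begin{equation}\label{nonzero}
G[D'](\cdot,y)\not\equiv0\qquad\text{for all }D'\in\mc V\setminus\{0\},\ y\in O .
\end{equation}

Let $d=(h,D)\in\mc X_w$, and take $x_n\to\infty$ with $x_{n+1}-x_n\to\infty$. The metrics $h(\cdot+x_n)$ converge smoothly to $h_*$. The TT condition is conformally covariant, so Lemma~\ref{lem:TT} applies. Along a subsequence we get TT tensors $D_n$ for $h(\cdot+x_n)$, with support in a fixed compact set, such that $D_n\to D_\infty\in\mc V\setminus\{0\}$. By the Arzel\`a-Ascoli theorem we may also assume that $\check d(\cdot+x_n)/w(x_n)$ converges smoothly on compact sets, to $d_\infty$ say. Put
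\[
d_\lambda=\Big(h,\ D+\lambda\sum_n(-1)^nw(x_n)D_n(\cdot-x_n)\Big).
\]
These are scattering data, and $d_\lambda\to d$ in $\mc X_w$ as $\lambda\to0$.

Fix $s,v,y$. Along even and odd $n$ respectively, $w(x_n)^{-1}\mc S_X\check d_\lambda(s,x_n+v-s,y)$ tends to
\[
\big(\mc S_Xd_\infty\pm\lambda\,\mc S_X(0,D_\infty)\big)(s,v-s,y).
\]
One of these two limits has norm at least $|\lambda\,\mc S_X(0,D_\infty)|$. Using $w(x_n+v)\le e^{|v|}w(x_n)$ and letting $s\to\infty$, we obtain
\[
\mc J(d_\lambda,y)\ge|\lambda|\sup_ve^{-|v|}|G[D_\infty](v,y)| .
\]
By \eqref{nonzero}, $d_\lambda\in\mc G_O$ for every $\lambda\ne0$.
\end{proof}

\begin{lemma}\label{lem:lower}
Let $d\in\mc G$, $\hat y_1\in\sph^2$ and $u_1\in\RR$. There are $c_0>0$ and $v_n\to\infty$ such that
\[
|X|\ge c_0w(v_n)\qquad\text{at all points of $\mc D$ with}\quad u\ge u_1,\quad|v-v_n|\le c_0,\quad\mathrm{dist}(\hat y,\hat y_1)\le c_0 .
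\]
\end{lemma}

\begin{proof}
By \eqref{bint}, $y$ has a limit $y_1$ along the generator $\hat y=\hat y_1$ of $\{u=u_0\}$. Again by \eqref{bint}, the $\ul L$-curve through $(u_0,v,\hat y_1)$ meets $\{s=s_1\}$ at $y=y_1+O(e^{-2s_1})+o(1)$, as $v\to\infty$. We integrate \eqref{estC} along this curve and use $|\sn\check X|\les w(v)$. At all of its points with $s\ge s_1$ this gives
\[
|\check X(u,v,\hat y_1)|\ge\tfrac12|\check X(s_1,v-s_1,y_1)|-\big(Ce^{-\mu s_1}+o(1)\big)w(v),
\]
where the right hand side is written in the coordinates $(s,x,y)$. Since $\mc J(d,y_1)>0$, for large $s_1$ this is $\gtrsim w(v)$ along a sequence $v_n\to\infty$. For $u\ge u_1$ we have $|X_*|\les V=o(w(v))$ by \eqref{lowerw}, so the same lower bound holds for $X$. It spreads to a neighbourhood of fixed size, because $|\sn X|+|\sn_LX|\les w(v)$ by \eqref{estB} and \eqref{eq:LX}.
\end{proof}

\subsection{Concluding the proof of Theorem~\ref{thm:sing}}

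\emph{Proof of (b).} We have $\pa_V\gamma=-X/V+O(1)$. Near any point of $\mc C^+$, Lemma~\ref{lem:lower} gives
\[
\int_{|v-v_n|\le c_0}|\pa_V\gamma|^2\,\de V\gtrsim e^{v_n}w(v_n)^2\gtrsim1,
\]
uniformly for $(U,\hat y)$ in a neighbourhood. Summing over a sparse subsequence shows that $\pa_V\gamma$ is not square integrable. Since the metric is bounded, neither are the Christoffel symbols.

\emph{Proof of (a).} Let $\tau$ be a unit speed timelike geodesic tending to $(U_1,0,\hat y_1)\in\mc C^+$. We first bound its velocity, as in \cite{Sb24}. From $\nabla U=L/(fV)$ we compute
\begin{equation}\label{hess}
\nabla^2U(L,\cdot)=0,\quad\nabla^2U(e_a,e_c)=\frac{X_{ac}}{fV},\quad\nabla^2U(\pa_U,e_a)=-\eta_a,\quad\nabla^2U(\pa_U,\pa_U)=-\pa_U\log f .
\end{equation}
The part of $\dot\tau$ tangent to the spheres has squared length at most $f\dot U\dot V$. Since $\ddot U=\nabla^2U(\dot\tau,\dot\tau)$,
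\[
|\ddot U/\dot U|\les\frac{w(v)}V|\dot V|+\frac{w(-u)}U|\dot U| .
\]
The right hand side is integrable, because $U$ and $V$ are monotone along $\tau$. The same bound holds for $V$. Thus $|\dot U|\sim|\dot V|\sim1$, the velocity $\dot\tau$ is bounded, and $U\gtrsim V$ on $\tau$. By \eqref{derivs} the Christoffel symbols are integrable along $\tau$. A parallel orthonormal frame along $\tau$ is therefore uniformly equivalent to the coordinate frame of \eqref{kruskal}.

Suppose now that $\tau$ has an endpoint in an extension with a locally Lipschitz metric. Choose a chart around the endpoint in which the metric is close to the Minkowski metric and the Christoffel symbols are bounded. Being timelike, $\tau$ has finite coordinate length in this chart. So its parallel frame is uniformly equivalent to this coordinate frame too.

For a loop $\mathfrak l$ in the development, based at a late point of $\tau$, let $|\mathfrak l|$ be its Euclidean length measured in the parallel frame, transported further along $\mathfrak l$. If $|\mathfrak l|$ is small, a continuity argument shows that the transported frame stays bounded in the chart, and that $\mathfrak l$ stays in the chart with coordinate length $O(|\mathfrak l|)$. As the Christoffel symbols are bounded,
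\begin{equation}\label{hol}
\text{the holonomy of $\mathfrak l$ is }\ \mathrm{Id}+O(|\mathfrak l|)\ \text{ in the parallel frame.}
\end{equation}

We construct loops that violate \eqref{hol}. Let $\tau_n$ be the point of $\tau$ with $v=v_n$, where $v_n$ is as in Lemma~\ref{lem:lower}. Put $V_n=e^{-v_n}$ and $w_n=w(v_n)$, so that $V_n=o(w_n)$. At $\tau_n$ there is a unit vector $\xi$ tangent to the sphere with $|X(\xi,\xi)|\ge c_0w_n/2$. Let $\mathfrak l_1$ be the geodesic of the sphere which starts at $\tau_n$ in the direction $\xi$ and has length $V_n$. Fix a large number $R$, and let $\mathfrak l_2$ be the image of $\mathfrak l_1$ in the sphere $v=v_n-R$ under the flow of $L$. Its length is $O(V_n)$, uniformly in $R$. Joining corresponding endpoints along $L$ gives a loop $\mathfrak l$ in a cone of constant $U$.

This loop has coordinate length $O(e^RV_n)$. By \eqref{derivs} and $U\gtrsim V$, the integral of the Christoffel symbols along it tends to zero as $n\to\infty$. Hence $|\mathfrak l|\les e^RV_n$, and the components of $\xi$ change by $o(1)$ under parallel transport along $\mathfrak l$.

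The total change of $\de U(\xi)$ around the loop is $\oint\nabla^2U(\dot{\mathfrak l},\xi)$. By \eqref{hess}, the two null sides contribute nothing. The side $\mathfrak l_1$ contributes $f^{-1}X(\xi,\xi)|_{\tau_n}+o(w_n)$. The side $\mathfrak l_2$ contributes at most
\[
CV_n\Big(\frac{w(v_n-R)}{e^RV_n}+1\Big)\le Ce^{-\mu R}w_n+o(w_n),
\]
with $C$ independent of $R$. For large $R$ the total change is therefore $\gtrsim w_n$. By \eqref{hol} it is $O(e^RV_n)=o(w_n)$. This contradiction proves (a), and with Proposition~\ref{prop:generic} the theorem follows. \qed

\begin{remark}
The proof allows $U_1=0$. Suppose that the data are as in Theorem~\ref{thm:exist}(i), with $\pp(x)$ constant near each end, and that they are generic at both ends. Then the conclusions hold on both horizons and on their intersection. In that case no past directed timelike geodesic can leave the development in a Lipschitz extension.
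\end{remark}

\section{Black holes from scattering data: proof of Theorem~\ref{thm:bh}}\label{sec:bh}

Let $g_*$ be the Kerr-de Sitter metric with parameters $\pp_0$, extended across the future event and cosmological horizons. Let $t_*$ be a time function that is regular across both, with $\pa_tt_*=1$, $\pa_\varphi t_*=0$ and spacelike level sets. We work on
\[
\mc M=\{t_*\ge T,\ r_1\le r\le r_3\},
\]
where $r_1$ is slightly smaller than $r_{\mc H}$, and $r_{\mc C}<r_2<r_3$ are chosen so that $\{r_2\le r\le r_3\}$ lies in the wave map slab of Proposition~\ref{prop:slab}. Let $\Upsilon(g)$ be the wave map gauge $1$-form with target $g_*$, and let $\mc P(g)$ be the corresponding reduced Einstein operator.

For large $T$, the proof of Proposition~\ref{prop:slab} provides a solution $g'$ on $\{t_*\ge T,\ r_2\le r\le r_3\}$ with $\Upsilon(g')=0$. All derivatives of $g'-g_*$ decay superexponentially. Put $g_0=g_*+\zeta(r)(g'-g_*)$, where $\zeta=0$ near and below $r_2$, and $\zeta=1$ near $r_3$. Then $\mc P(g_0)$ is supported in $r_2<r<r_3$ and decays superexponentially.

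Let $\zeta_1$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. We solve backwards
\[
\mc P(g_n)=\zeta_1(t_*-n)\,\mc P(g_0),\qquad g_n=g_0\quad\text{for }t_*\ge n+1 .
\]
By the domain of dependence property, $g_n=g_0$ for $r\le r_{\mc H}$ and near $r=r_3$, so no boundary condition is needed. As long as $g_n-g_*$ is small in $C^2$, the standard tame energy estimate gives, for each $k$,
\[
\|(g_n-g_0,\pa_{t_*}(g_n-g_0))(t_*)\|_{H^{k+1}\times H^k}\le C_k\int_{t_*}^\infty e^{C_k(t'-t_*)}\|\mc P(g_0)(t')\|_{H^k}\,\de t' .
\]
The right hand side decays superexponentially, uniformly in $n$. For large $T$ the case $k=4$ shows that $g_n$ exists on all of $\mc M$. The other cases give a subsequence converging smoothly to a solution $g$ of $\mc P(g)=0$, with $g-g_*$ decaying superexponentially.

By the Bianchi identity, $\Upsilon(g)$ solves a homogeneous linear wave equation with bounded coefficients. It vanishes near $r=r_1$ and $r=r_3$. Its energy at time $t_*$ is thus at most $Ce^{C(t'-t_*)}$ times its energy at any later time $t'$. Letting $t'\to\infty$ gives $\Upsilon(g)=0$. So $g$ solves \eqref{EVE}. It equals $g'$ near $r=r_3$, and therefore joins smoothly onto the development of $d$.

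Finally, $g=g_*$ for $r\le r_{\mc H}$. So $\{r=r_{\mc H}\}$ is null and future complete, and no causal curve escapes from behind it. For $r>r_{\mc H}$ we have $|g-g_*|\le o(1)(r-r_{\mc H})$ as $T\to\infty$. Add to the regular outgoing principal null field of $g_*$ a small multiple of $r-r_{\mc H}$ times a stationary future timelike field. The sum $Z$ satisfies $Zr\gtrsim r-r_{\mc H}$ and $-g_*(Z,Z)\gtrsim r-r_{\mc H}$. It is therefore timelike for $g$ on $\{r>r_{\mc H}\}$, and its integral curves reach $r=r_3$, from where causal curves reach $\Sigma^+$. Hence $\{r=r_{\mc H}\}$ is the event horizon. \qed

\appendix
\section{Transverse traceless tensors with compact support}

Compactly supported TT tensors exist for every metric \cite{Del}. We need them to depend continuously on the metric, in the following sense.

\begin{lemma}\label{lem:TT}
Let $\mathsf B\subset\RR^3$ be a ball. There is an integer $n_0$ with the following property. Let $h_n$ converge smoothly to the Euclidean metric near $\ol{\mathsf B}$. Let $\mc V$ be an $(n_0+1)$-dimensional space of smooth Euclidean TT tensors supported in $\mathsf B$. Then along a subsequence there are smooth TT tensors $D_n$ for $h_n$, supported in $\ol{\mathsf B}$, which converge smoothly to a nonzero element of $\mc V$.
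\end{lemma}

\begin{proof}
We use the Bogovski\u{\i} operator $\mc B_0$ of \cite{CM}. It is a pseudodifferential operator of order $-1$ which preserves support in $\ol{\mathsf B}$, and $\dv\mc B_0F=F-\vartheta\int F$ for a fixed $\vartheta\in C_c^\infty(\mathsf B)$. Apply it three times to each component of a vector field $F$. This gives
\[
F=\sum_{|\alpha|=3}\pa^\alpha\mc B_\alpha F+\pi F,
\]
where the $\mc B_\alpha$ have order $-3$, and $\pi$ is smoothing with range a subspace of $C_c^\infty(\mathsf B)$ of finite dimension $n_0$.

Euclidean conformal Killing fields are polynomials of degree at most $2$. Hence every third derivative of a vector field is a constant linear combination of second derivatives of its tracefree symmetrised gradient. Transposing, we find second order operators $C_\alpha$ with values in tracefree symmetric tensors such that $\pa^\alpha=\dv\circ\,C_\alpha$. So $\mc B=\sum C_\alpha\mc B_\alpha$ has order $-1$, preserves support in $\ol{\mathsf B}$, and satisfies $\dv\mc B+\pi=\mathrm{Id}$.

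Let $\Pi_n$ take the $h_n$-tracefree part, and put $T_n=\dv_{h_n}\Pi_n\mc B+\pi$. For each $k$, $T_n$ tends to the identity in operator norm on the $H^k$ fields supported in $\ol{\mathsf B}$. For large $n$ it is invertible on $L^2$ and elliptic of order $0$. Thus for $\dot D\in\mc V$ the field
\[
F_n=-T_n^{-1}\dv_{h_n}\Pi_n\dot D
\]
is smooth, is supported in $\ol{\mathsf B}$, and tends to zero in $C^\infty$, uniformly for bounded $\dot D$. It satisfies $\dv_{h_n}\Pi_n(\dot D+\mc BF_n)=-\pi F_n$. The linear map $\dot D\mapsto\pi F_n$ has rank at most $n_0$, so it annihilates a unit vector $\dot D_n\in\mc V$. Take $D_n=\Pi_n(\dot D_n+\mc BF_n)$, along a subsequence for which $\dot D_n$ converges.
\end{proof}

\end{document}
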